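\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{Var}

\begin{document}

\title[First-passage percolation up to width $n^{1/d}$]{Gaussian fluctuations and geodesic wandering in first-passage percolation up to width $n^{1/d}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In first-passage percolation on $\Z^d$, the time needed to cross the cylinder $[0,n]\times[-h,h]^{d-1}$ is shown to be asymptotically Gaussian whenever $h\le n^\alpha$ with $\alpha<1/d$. We also show that the unrestricted geodesic from $0$ to $ne_1$ leaves every such cylinder with probability tending to one. In both problems the exponent $1/d$ replaces $1/(d+1)$, which is due to Chatterjee and Dey for the first and to Licea, Newman and Piza for the second. Nothing is assumed about the limit shape or the existence of exponents. Both theorems come from one estimate: all crossing times of a suitable block of width $h$ agree up to $h^{1/2+o(1)}$. If the limit shape is curved on the axis, the estimate also gives the upper bound in the variance conjecture of Chatterjee and Dey, up to a factor $h^{o(1)}$, in every dimension.
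\end{abstract}
\maketitle

\section{Introduction}

We first recall the model and what is known about it in cylinders, and then state the results.

\subsection{The model}
First-passage percolation goes back to Hammersley and Welsh \cite{HW}. Fix $d\ge2$ and give the nearest-neighbor edges of $\Z^d$ independent nonnegative weights $\omega_e$ with distribution function $F$. The weight $\omega(\cP)$ of a path is the sum of the weights of its edges. The passage time $a(x,y)$ is the least weight of a path from $x$ to $y$, and a minimizing path is a geodesic.

Let $\lambda$ be the bottom of the support of $F$. Throughout, $F$ is \emph{admissible} in the sense of \cite{CD}: it is nondegenerate and $F(\lambda)<p_c(d)$, the threshold of bond percolation. We also assume that for some $K<\infty$,
\begin{equation}\label{tail}
\pr(\omega_e>s+K)\le \tfrac12\,\pr(\omega_e>s)\qquad\text{for all }s\ge0 .
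\end{equation}
All bounded laws satisfy \eqref{tail}, and so do the exponential, gamma and geometric laws. Atoms are allowed.

We write $x=(x_1,\bar x)$ with $\bar x\in\R^{d-1}$, and $|\cdot|$ is the supremum norm. For an integer $h\ge1$, three passage times are attached to the cylinder $\Z\times[-h,h]^{d-1}$:
\begin{itemize}
\item $a_n(h)$ is the least weight of a path from $0$ to $ne_1$ in the cylinder;
\item $t_n(h)$ is the same minimum over paths in the block $[0,n]\times[-h,h]^{d-1}$;
\item $T_n(h)$ is the least weight of a path in this block joining its two end faces.
\end{itemize}
Thus $T_n(h)\le a_n(h)\le t_n(h)$.

\subsection{Limit shape}
The time constant $\nu(x)=\lim_n \E\, a(0,nx)/n$ extends to a norm on $\R^d$, whose unit ball is the limit shape \cite{K86,ADH}. It has the symmetries of the lattice. Put $\nu_1=\nu(e_1)$. Symmetry and convexity give $\nu(x)\ge\nu_1|x|$. The shape is expected to have positive and finite curvature. We know of no proof of either property for any $F$ when $d\ge3$.

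\subsection{Limit theorems in cylinders}
For fixed $h$ the passage times are asymptotically Gaussian \cite{Ahl,CD}. Chatterjee and Dey \cite{CD} proved that this persists for $h\le n^\alpha$ with $\alpha<1/(d+1)$, if all moments of $F$ are finite. They asked how large $\alpha$ can be; see also \cite[Section 3.7.2]{ADH}. They conjectured that the threshold is the wandering exponent of the unrestricted geodesic. In many cases they derived this from four unproven hypotheses on exponents, curvature and monotonicity of the variance. They also conjectured that, in the plane, $\var a_n(h)$ has order $n/\sqrt h$ for $h\ll n^{2/3}$. Related fluctuation bounds on tubes are in \cite{DHO}.

The exponent $1/(d+1)$ has a simple origin. The variance is at least of order $n/h^{d-1}$, and two paths in the cylinder can be joined at a cost of order $h$. The cylinder behaves one-dimensionally once the standard deviation exceeds this cost, that is, once $n\gg h^{d+1}$.

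\subsection{Our results}
We lower the cost of joining from $h$ to $h^{1/2+o(1)}$. The first consequence is the following theorem, in which $\Phi$ is the standard normal distribution function.

\begin{thm}\label{thm:clt}
Let $0<\alpha<1/d$. There is $c>0$ such that for all large $n$ and all $1\le h\le n^\alpha$,
\[
\sup_{x\in\R}\left|\pr\left(\frac{a_n(h)-\E a_n(h)}{\sqrt{\var a_n(h)}}\le x\right)-\Phi(x)\right|\le n^{-c}.
\]
The same holds for $t_n(h)$ and $T_n(h)$.
\end{thm}

The second consequence concerns the model with no restriction on the paths.

\begin{thm}\label{thm:wander}
Let $0<\alpha<1/d$. There is $c>0$ such that for all large $n$,
\[
\pr\bigl(\text{some geodesic from $0$ to $ne_1$ lies in }\Z\times[-n^\alpha,n^\alpha]^{d-1}\bigr)\le n^{-c}.
\]
\end{thm}

Only the third result involves a hypothesis on the limit shape.

\begin{thm}\label{thm:var}
Suppose that for some $c>0$ we have $\nu(1,v)\ge\nu_1+c|v|^2$ whenever $|v|\le2$. For every $\eps>0$ there is $C$ such that for all $n,h\ge1$,
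\[
\var a_n(h)\le Ch^{\eps}\Bigl(h+\frac n{\sqrt h}\Bigr),\qquad
0\le\E a_n(h)-n\nu_1\le Ch^\eps\Bigl(\sqrt h+\frac nh\Bigr).
\]
\end{thm}

For $h\le n^{2/3}$ the variance bound reads $Cnh^{-1/2+\eps}$. This is the upper half of the variance conjecture of \cite{CD}, up to $h^\eps$.

These theorems do not settle the conjectures of \cite{CD}. We do not reach the conjectured Gaussian threshold, and we do not prove the lower half of the variance conjecture. Condition \eqref{tail} is also stronger than the moment assumptions made there.

\subsection{Fluctuation exponents}
Geodesics of length $n$ are believed to stray from the straight line by about $n^{\xi}$, with $\xi=2/3$ in the plane and $\xi\ge1/2$ in all dimensions. Licea, Newman and Piza \cite{LNP} proved $\xi\ge1/(d+1)$ for point-to-point geodesics. Their larger bounds concern modified exponents. Theorem \ref{thm:wander} gives $\xi\ge1/d$ along the axis, so $\xi\ge1/2$ on $\Z^2$ and $\xi\ge1/3$ on $\Z^3$. The square-root cost of joining is the predicted order in the plane. To go further there by this method one needs a better lower bound on the variance.

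\subsection{Comparison with recent work}
For rotationally invariant models, Basu, Sidoravicius and Sly \cite{BSS} and Armstrong and Bou-Rabee \cite{AB} have improved the upper bound on the unrestricted variance by a power. Strict convexity and differentiability of the planar limit shape for exponential weights are announced in \cite{OAI}.

Spece \cite{S1,S2} describes several unrefereed drafts on planar models. One, entitled \emph{Two sources and the fluctuation scale in planar first-passage percolation}, announces a variance bound of order $n^{2/3}$ for continuum metrics. Another, \emph{Fluctuations and curvature in planar first-passage percolation}, announces uniform curvature of the limit shape on $\Z^2$. If correct, the latter would supply the hypothesis of Theorem \ref{thm:var} for $d=2$, and its methods may well go beyond our planar results. We know these drafts only through \cite{S1,S2} and use nothing from them. The idea of comparing two sources should be credited to the first, and we claim no priority for Proposition \ref{prop:two}. Our arguments use neither planarity nor rotational symmetry.

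Several other ideas are borrowed. Moving one cluster relative to another recalls the coupling which shows that spreading out the initial set helps the one-dimensional contact process \cite[Chapter VI]{Lig}. The resampling in Lemma \ref{lem:contact} is in the spirit of van den Berg and Kesten \cite{BK}. Playing parallel cylinders against a variance bound comes from \cite{NP,LNP}. The recursion in Section \ref{sec:proofs} is a version of the renormalization in \cite{CD}.

\subsection{Structure of the paper}
Section \ref{sec:block} states the block estimate behind all three theorems. Section \ref{sec:two} compares passage times from two sources. Sections \ref{sec:lower} and \ref{sec:upper} turn this comparison into lower and upper bounds for passage times. Section \ref{sec:steer} proves the block estimate by steering paths inside the cylinder. The three theorems are deduced in Section \ref{sec:proofs}.

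\section{The block estimate}\label{sec:block}

Put $p_*=\nu_1/(4d)$. For $p\in\R^{d-1}$ with $|p|\le p_*$, and for $0\le\theta\le p_*$, define
\[
H(p)=\max_{v\in\R^{d-1}}\{p\cdot v-\nu(1,v)+\nu_1\},\qquad H^*(\theta)=\max_{|p|\le\theta}H(p).
\]
Since $\nu(x)\ge\nu_1|x|$, the first maximum is attained at some $|v|\le2$, and $0\le H(p)\le d|p|\le\nu_1/4$. The function $H$ is convex, vanishes at $0$, and is invariant under signed permutations of the coordinates. Hence
\begin{equation}\label{Hprop}
H^*(\theta)/\theta\text{ is nondecreasing},\qquad H(p)\ge H^*(|p|/d).
\end{equation}
Let $\mathcal K=\{q\in\R^d:q\cdot x\le\nu(x)\text{ for all }x\}$. Then $(b,p)\in\mathcal K$ whenever $|b|\le\nu_1-H(p)$.

For $v,w\in[-h,h]^{d-1}\cap\Z^{d-1}$, let $t_k(v,w)$ be the least weight of a path from $(0,v)$ to $(k,w)$ in $[0,k]\times[-h,h]^{d-1}$. We write $\|\cdot\|_m$ for the $L^m$ norm.

\begin{thm}\label{thm:block}
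Fix $\eps\in(0,1/2)$. For every $h\ge1$ there is an integer $\ell=\ell(h)\in[1,h^{d+\eps}]$ such that for every $m\ge1$,
\begin{align}
\Bigl\|\max_{v,w}|t_k(v,w)-k\nu_1|\Bigr\|_m&\le Ch^{1/2+\eps}\qquad(\ell\le k\le2\ell),\label{block1}\\
\|a_k(h)-k\nu_1\|_m&\le Ch^{1/2+\eps}\qquad(1\le k\le2\ell),\label{block2}
\end{align}
where $C$ depends only on $d,F,\eps,m$. For large $h$ one has $\ell\ge\sqrt h/H^*(h^{-1/2+\eps})$.
\end{thm}

Besides the Rosenthal \cite{Ros} and Berry--Esseen inequalities, we quote three facts. Here and below $c$ and $C$ are positive constants that may change from line to line. Note that \eqref{tail} implies a finite exponential moment.

\begin{itemize}
\item[(F1)] \cite[Proposition 5.8]{K86}. Suppose i.i.d.\ nonnegative weights vanish with probability less than $p_c(d)$. Then, with probability at least $1-Ce^{-cR}$, every self-avoiding path from $0$ with at least $R$ edges has weight at least $cR$.
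\item[(F2)] \cite{K93,Tal,Alex}. For $x\in\Z^d$, $\pr(|a(0,x)-\nu(x)|>|x|^{2/3})\le C\exp(-|x|^c)$. This combines concentration on the scale $|x|^{1/2}$ with the bound $0\le\E a(0,x)-\nu(x)\le C|x|^{1/2}\log(2+|x|)$.
\item[(F3)] \cite[Lemma 4.1]{CD}. If $n\ge Ch$, then $\var T_n(h)\ge cn/h^{d-1}$.
\end{itemize}

Sections \ref{sec:two} to \ref{sec:steer} use a large parameter $N$. A quantity is \emph{polynomial} if it is bounded by $N^B$ for a constant $B$. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(N^{-D})$ for every $D$. This is understood uniformly over polynomial parameters, for each fixed $B$. We may intersect polynomially many such events, and we do so without comment when a statement is needed at all points of a box of polynomial size. For instance, w.o.p.\ all weights in such a box are at most $\log^2N$.

\section{Comparison of two sources}\label{sec:two}

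Call $q\in\R^d$ \emph{interior} if $q\cdot x\le\nu(x)-N^{-B}|x|$ for all $x$, for a constant $B$. Let $q$ be interior. Let $V$ be either $\Z^d$ or a hyperplane $\{y\in\Z^d:y_1=t\}$ with $t$ polynomial. Define
\begin{equation}\label{defG}
G(x)=\min_{y\in V}\{a(x,y)-q\cdot(y-x)\}.
\end{equation}
This field is stationary under translations orthogonal to $e_1$.

Some crude bounds will be used repeatedly. By (F2), for $C$ large enough, w.o.p.\ the expression in braces is at least $N^{-B}|y-x|/2$ whenever $|y-x|\ge N^C$. A straight path bounds $G(x)$ from above. So for polynomial $x$, w.o.p.\ $|G(x)|$ is polynomial, and so are the endpoint and the weight of every optimal path. By (F2) again, these paths lie in a box of polynomial size. The same bounds show that each moment of $G(x)$ is polynomial.

\begin{prop}\label{prop:two}
Let $\eps>0$, and let $u\in\Z^d$ be polynomial with $u_1=0$. Then w.o.p.
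\[
|G(u)-G(0)|\le N^\eps|u|^{1/2}.
\]
\end{prop}

To avoid ties, add to each weight an independent uniform variable on $[0,\eta]$, with $\eta>0$ small. The crude bounds hold uniformly in $\eta$. So does \eqref{tail}, after increasing $K$ by one. We prove moment bounds that are uniform in $\eta$, and they pass to the limit $\eta\downarrow0$ by Fatou's lemma.

Fix $u\ne0$ and a polynomial $s>0$. We discard countably many values of $s$, so that almost surely no ties occur below. Start a source of type 1 at $0$ at time $0$, and a source of type 2 at $u$ at time $s+q\cdot u$. The arrival time at $y$ is
\[
\zeta(y)=\min\{a(0,y),\ a(u,y)+s+q\cdot u\},
\]
and $y$ receives the type of the source that attains the minimum. The optimal paths form a forest, and the type is constant along each of them. We have
\[
M:=\min\{G(0),G(u)+s\}=\min_{y\in V}\{\zeta(y)-q\cdot y\}.
\]
Let $\gamma$ be the path of the forest leading to the minimizing $y$. A \emph{contact} is a pair of neighbors $(z,z')$ such that $z\in\gamma$, the type of $z'$ differs from that of $z$, and $\zeta(z')<\zeta(z)$. Let $\Lambda$ be a box of polynomial size that contains $\gamma$ w.o.p. Let $X$ be the number of contacts with $z\in\Lambda$.

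\begin{lem}\label{lem:shift}
If $e\in\{\pm e_2,\dots,\pm e_d\}$, then for every $D$,
\[
\E\min\{G(0),G(u+e)+s\}\le\E M+2(\log N)^2\,\E X+O(N^{-D}).
\]
\end{lem}

\begin{proof}
We build a new environment $\omega'$. Process the vertices in increasing order of $\zeta$. When a vertex is processed, reveal one at a time the weights of its edges that are still hidden. The next vertex to be processed, and its type, are determined by the weights revealed so far.

If the edge $f$ is revealed by a vertex of type 1, write its weight in position $f$ of $\omega'$. If it is revealed by a vertex of type 2, write its weight in position $f+e$. In either case discard the weight if that position is already filled. Positions that are never filled receive fresh independent weights. Each position is filled once, and the decision to fill it is made before the value is seen. Therefore $\omega'$ has the law of $\omega$.

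Let $\gamma'=\gamma$ if $\gamma$ has type 1, and $\gamma'=\gamma+e$ otherwise. Let $M'$ be the value of $\min\{G(0),G(u+e)+s\}$ in $\omega'$. Since $V+e=V$, using $\gamma'$ as a trial path gives
\[
M'\le M+\omega'(\gamma')-\omega(\gamma).
\]
Each edge $f$ of $\gamma$ is revealed by a vertex of the type of $\gamma$. Its weight is therefore copied to the corresponding edge of $\gamma'$, unless it is discarded. If it is discarded, one of the edges $f\pm e$ was revealed earlier by a vertex $z'$ of the other type. This vertex is adjacent to an endpoint $z$ of $f$ and was processed before $z$, so $(z,z')$ is a contact.

A contact is charged in this way by at most two edges of $\gamma$. Hence $M'\le M+2(\log N)^2X$ w.o.p. The exceptional event contributes $O(N^{-D})$ to the expectation, by the crude moment bounds.
\end{proof}

The next lemma says that contacts require a near tie between the sources, and that even then there are few of them.

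\begin{lem}\label{lem:contact}
For every $D$,
\[
\E X\le(\log N)^C\,\pr\bigl(|G(0)-G(u)-s|\le K\bigr)+O(N^{-D}).
\]
\end{lem}

\begin{proof}
Call a contact \emph{tight} if $\zeta(z')+\omega_{zz'}\le\zeta(z)+K$. In that case the losing source can travel to $z'$, step to $z$ and follow $\gamma$, at a total cost of at most $M+K$. So a tight contact forces $|G(0)-G(u)-s|\le K$.

\smallskip\noindent\emph{Step 1: reduction to tight contacts.}
Condition on all weights except $\omega_{zz'}$. An edge between different types is not in the forest. Thus $(z,z')$ is a contact exactly when it is one with this edge removed and $\omega_{zz'}>\zeta(z)-\zeta(z')$, where $\zeta$ is computed with the edge removed. By \eqref{tail}, a contact is then tight with conditional probability at least $1/2$. It suffices to count tight contacts.

\smallskip\noindent\emph{Step 2: late contacts.}
Let $R=\lceil\log^2N\rceil$. Call a tight contact $(z,z')$ \emph{late} if no tight contact occurs at a vertex more than $R$ steps after $z$ along $\gamma$. There are at most $2d(R+1)$ late contacts. Hence
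\begin{equation}\label{late}
\sum_{z,z'}\pr\bigl((z,z')\text{ is late}\bigr)\le2d(R+1)\,\pr\bigl(|G(0)-G(u)-s|\le K\bigr).
\end{equation}

\smallskip\noindent\emph{Step 3: making a contact late.}
Choose $\delta>0$ with $F(\lambda+3\delta)<p_c(d)$, and take $\eta\le\delta$. Call an edge \emph{heavy} if its weight exceeds $\lambda+3\delta$, and \emph{light} if its weight is at most $\lambda+2\delta$. An edge is light with probability at least $F(\lambda+\delta)>0$. Fix an integer $k>K/\delta$. Apply (F1) to the indicators of heavy edges. It shows that w.o.p.\ every self-avoiding path with $R$ edges that starts in $\Lambda$ contains $k$ heavy edges.

For a set $S$ of $k$ edges, let $E(z,z',S)$ be the event that $(z,z')$ is a tight contact and that $S$ consists of heavy edges among the $R$ edges of $\gamma$ following $z$. On this event, make all edges of $S$ light. We claim that $(z,z')$ is late in the new configuration.

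The weight of $\gamma$ drops by some $\Gamma>K$, and no self-avoiding path gains more. So $\gamma$ remains optimal. A path from a source cannot reach $S$ before time $\zeta(z)$. So the times and types of $z$ and $z'$ do not change, and $(z,z')$ is still a tight contact.

Suppose that in the new configuration $(y,y')$ is a tight contact, with $y$ more than $R$ steps after $z$. The optimal path to $y'$ has the losing type, so it avoids $\gamma$, and in particular $S$. Followed by the edge $y'y$, it reaches $y$ by time $\zeta(y)-\Gamma+K<\zeta(y)$, where $\zeta$ denotes the old arrival time. This path has the same weight in the old configuration, which contradicts the definition of $\zeta(y)$. The claim follows.

Resampling the weights in $S$ preserves the law of the environment. It makes them all light with probability at least $F(\lambda+\delta)^k$, independently of the old weights. Therefore
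\[
\pr\bigl(E(z,z',S)\bigr)\le C\,\pr\bigl((z,z')\text{ is late}\bigr).
\]
W.o.p., each tight contact with $z\in\Lambda$ is either late already, or $E(z,z',S)$ occurs for one of at most $(CR)^{dk}$ sets $S$. Sum over $S$ and $(z,z')$, and use \eqref{late}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:two}]
Take a lattice path $0=u^0,u^1,\dots,u^J=u$ in $\{x_1=0\}$ with distinct vertices and $J\le d|u|$. Put $Y_j=(G(0)-G(u^j))_+$. For $s>0$,
\[
\E(Y_j-s)_+=\E G(0)-\E\min\{G(0),G(u^j)+s\}.
\]
Apply the two lemmas at $u^j$ with $e=u^{j-1}-u^j$. For almost every polynomial $s>0$ they give
\[
\E(Y_j-s)_+\le\E(Y_{j-1}-s)_++(\log N)^C\,\pr(|Y_j-s|\le K)+O(N^{-D}).
\]
Let $m\ge2$ be even. Multiply by $s^{m-2}$ and integrate over $0<s<N^{B}$. Since $Y_j\le a(0,u^j)+|q\cdot u^j|$, the range $s\ge N^B$ contributes at most $1$ to the full integral if $B$ is large. We obtain
\[
\E Y_j^m\le\E Y_{j-1}^m+C_m(\log N)^C\bigl(1+\E Y_j^{m-2}\bigr).
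\]
As $Y_0=0$, induction on $m$ gives $\E Y_j^m\le C_m'\bigl((\log N)^Cj\bigr)^{m/2}$. By stationarity, $G(u)-G(0)$ has the law of $G(0)-G(-u)$, so the other tail obeys the same bound. Markov's inequality with large $m$ completes the proof.
\end{proof}

We now return to the original weights. Let $G^R(x)$ be defined as in \eqref{defG}, using only paths whose vertices $z$ satisfy $|\bar z-\bar x|\le R$. The following lemma upgrades events of polynomially small probability to overwhelming ones.

\begin{lem}\label{lem:upgrade}
Let $\eps>0$ and $b\in\R$. Let $R\ge1$ be polynomial, and put $\kappa=N^\eps\sqrt R$. Suppose that w.o.p., $G(0)\le b$ implies $G^R(0)=G(0)$. If $\pr(G(0)\le b-\kappa)\ge N^{-B}$ for a constant $B$, then $G(0)\le b+\kappa$ w.o.p.
\end{lem}

\begin{proof}
Let $J=\lceil\log^2N\rceil$ and $x^j=3j\lceil R\rceil e_2$ for $1\le j\le J$. The events $E_j=\{G^R(x^j)\le b\}$ are independent and have a common probability $\pi$. By Proposition \ref{prop:two}, w.o.p.\ $|G(x^j)-G(0)|\le\kappa$ for all $j$.

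Thus w.o.p.\ the event $G(0)\le b-\kappa$ implies every $E_j$. This gives $\pi^J\ge N^{-B}/2$, and so $\pi\ge1/2$ for large $N$. Consequently w.o.p.\ some $E_j$ occurs, and then $G(0)\le G(x^j)+\kappa\le b+\kappa$.
\end{proof}

\section{Lower bounds for passage times}\label{sec:lower}

\begin{prop}\label{prop:lower}
Let $\eps>0$ and $N^{-B}\le\theta\le1$. Suppose that $q+(0,p)\in\mathcal K$ for all $|p|\le\theta$. Then w.o.p.
\[
a(0,y)\ge q\cdot y-N^\eps/\theta\qquad\text{for all }|y|\le N^B.
\]
\end{prop}

\begin{proof}
Multiply $q$ by $1-N^{-B-1}$ and halve $\theta$. This changes $q\cdot y$ by at most $1$, so we may assume that every vector $q+(0,p)$ with $|p|\le\theta$ is interior. For an interior vector $q'$, put
\[
Z_{q'}(x)=\max_{y\in\Z^d}\{q'\cdot(y-x)-a(x,y)\}\ge0 .
\]
This is $-G(x)$ with $V=\Z^d$, and it is stationary under all lattice translations. By the triangle inequality, $Z_{q'}$ vanishes at any maximizer $y$. W.o.p.\ the maximizers for $Z_{q'}(0)$ lie in a box of polynomial size. A union bound gives
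\begin{equation}\label{zero}
\pr(Z_{q'}(0)=0)\ge N^{-C}.
\end{equation}

Fix an integer $J$. For $0\le j\le J$ let $Q_j=\{q+(0,p):|p|\le(1-j/J)\theta\}$. Suppose that $Z_{q'}(0)\le s_j$ w.o.p.\ for every $q'\in Q_j$, where $s_j\ge1$ is polynomial. By the crude bounds this holds for $j=0$ with $s_0=N^C$.

Let $q'\in Q_{j+1}$, and let $z$ be a vertex of an optimal path for $Z_{q'}(0)$. W.o.p., for all such $z$ and all $2\le i\le d$,
\[
q'\cdot z-a(0,z)\ge Z_{q'}(0)-Z_{q'}(z)\ge-s_j,\qquad
\Bigl(q'\pm\frac\theta Je_i\Bigr)\cdot z-a(0,z)\le s_j .
\]
Hence $|\bar z|\le R:=2Js_j/\theta$. So the first hypothesis of Lemma \ref{lem:upgrade} holds for every $b$.

Put $\kappa=N^{\eps/4}\sqrt R$. Suppose $\pr(Z_{q'}(0)\ge3\kappa)\ge N^{-D}$ for some fixed $D$ and arbitrarily large $N$. The lemma with $b=-2\kappa$ then gives $Z_{q'}(0)\ge\kappa$ w.o.p., contrary to \eqref{zero}. We may therefore take $s_{j+1}=3\kappa$, that is,
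\[
\theta s_{j+1}=3N^{\eps/4}\sqrt{2J\theta s_j}.
\]
It follows that $\theta s_J\le18JN^{\eps/2}N^{C2^{-J}}$. For large fixed $J$ this is $o(N^\eps)$. Since $q\in Q_J$, the proof is complete.
\end{proof}

For $|p|+2\theta\le p_*$, define
\[
H^+(p,\theta)=\max_{|p'-p|\le2\theta}H(p').
\]

\begin{cor}\label{cor:lower}
Let $\eps>0$, $N^{-B}\le\theta\le1$ and $|p|+2\theta\le p_*$. Then w.o.p., for all $x$ and $y=x+(t,w)$ in a box of polynomial size,
\[
a(x,y)\ge\bigl(\nu_1-H^+(p,\theta)\bigr)|t|+p\cdot w+\theta|w|-N^\eps/\theta .
\]
\end{cor}

\begin{proof}
Apply Proposition \ref{prop:lower} to the vectors $\bigl(\pm(\nu_1-H^+(p,\theta)),p\bigr)\pm\theta e_i$, $2\le i\le d$, with all choices of signs.
\end{proof}

\section{Upper bounds for passage times}\label{sec:upper}

Consider a path from $x$ to $y$ with $x_1\le y_1$. Its \emph{duration} is $y_1-x_1$, and its \emph{excess} is its weight minus $\nu_1(y_1-x_1)$. Its \emph{range} is the maximum of $|\bar z-\bar x|$ over its vertices $z$. Its \emph{overshoot} is the maximal distance of $z_1$ from $[x_1,y_1]$.

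\begin{prop}\label{prop:step}
Let $\eps,p,\theta$ be as in Corollary \ref{cor:lower}. Let the number $\sigma$ and the integer $t\ge1$ be polynomial, with
\[
\sigma\theta\ge N^\eps,\qquad t\bigl(H^+(p,\theta)-H(p)\bigr)\le\sigma .
\]
Then w.o.p.\ there is a path from $0$ to some point $(t,w)$ with excess at most $p\cdot w-tH(p)+4\sigma$, range at most $6\sigma/\theta$, and overshoot at most $6\sigma/\nu_1$.
\end{prop}

\begin{proof}
Write $H^+=H^+(p,\theta)$. Define $G$ with the interior vector $q=(0,p)$ and $V=\{y_1=t\}$. Put $G_*=G(0)-(\nu_1-H^+)t$.

Let $z$ be a vertex of an optimal path. Apply Corollary \ref{cor:lower} to the two parts of the path, before and after $z$. W.o.p.,
\begin{equation}\label{local}
G_*\ge(\nu_1-H^+)\bigl(|z_1|+|t-z_1|-t\bigr)+\theta|\bar z|-2\sigma .
\end{equation}
Since $\nu_1-H^+\ge\nu_1/2$ and $H^+\ge H(p)$, an optimal path has all three required properties once $G_*\le4\sigma$.

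We first show that $G_*$ is small with at least polynomial probability. Let $v$ attain the maximum defining $H(p)$, and put $q^*=(\nu_1-H(p),p)$. Then $q^*\cdot(1,v)=\nu(1,v)$. Let $J=\lceil N\rceil t^2$, and let $x$ be a lattice point nearest to $Jt(1,v)$. By (F2), w.o.p.\ $a(0,x)\le q^*\cdot x+J$, and the geodesics from $0$ to $x$ lie in a box of polynomial size.

Cut such a geodesic at its first visits to the planes $\{y_1=jt\}$, $0<j<J$. One of the $J$ pieces, say from $y$ to $y'$, has weight at most $q^*\cdot(y'-y)+1$. A union bound over $y$ and stationarity give
\[
\pr(G_*\le\sigma+1)\ge N^{-C}.
\]

Now apply Lemma \ref{lem:upgrade} with $R=6\sigma/\theta$, with $\eps/4$ in place of $\eps$, and with $b$ the level corresponding to $G_*=3\sigma$. Its first hypothesis holds by \eqref{local}. Moreover
\[
\kappa=N^{\eps/4}\sqrt R\le\sqrt6\,N^{-\eps/4}\sigma\le\sigma,
\]
so its second hypothesis holds as well. Hence $G_*\le4\sigma$ w.o.p.
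\end{proof}

Comparing these bounds with (F3) shows that $H$ cannot be too flat.

\begin{prop}\label{prop:H}
For every $\eps>0$ and all small enough $\theta>0$, we have $H^*(\theta)\ge\theta^{2d-1+\eps}$.
\end{prop}

\begin{proof}
Take $N=1/\theta$ and $A=N^{\eps'}$, where $\eps'>0$. Put
\[
\sigma=A/\theta,\qquad h=\lceil6\sigma/\theta\rceil,\qquad t=\lceil A\sigma^2h^{d-1}\rceil .
\]
Suppose that $tH^*(2\theta)\le\sigma$. Proposition \ref{prop:step} and Corollary \ref{cor:lower}, both with $p=0$, give $|T_t(h)-t\nu_1|\le4\sigma$ w.o.p. As $T_t(h)$ has polynomial moments, $\var T_t(h)\le17\sigma^2$. But (F3) gives $\var T_t(h)\ge cA\sigma^2$, a contradiction for small $\theta$. Hence
\[
H^*(2\theta)>\sigma/t\ge cA^{-d-1}\theta^{2d-1}.
\]
Since $\eps'$ is arbitrary, the result follows.
\end{proof}

\section{Proof of Theorem \ref{thm:block}}\label{sec:steer}

For bounded $h$ we may take $\ell=1$. So let $h$ be large, and fix $\eps\in(0,1/20)$. We prove the theorem with a constant multiple of $\eps$ in place of $\eps$. Set
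\[
N=h,\qquad A=h^\eps,\qquad\sigma=A\sqrt h,\qquad r_0=A^5\sigma,
\]
and define
\[
\tau(r)=\frac{\sigma}{H^*(12\sigma/r)}\qquad(r_0/A\le r\le h).
\]
The function $\tau$ is continuous, nondecreasing and at least $\sigma$. By Proposition \ref{prop:H},
\begin{equation}\label{taubounds}
\tau(r_0)\le A^{10d}\sigma,\qquad\tau(h)\le Ah^d .
\end{equation}

We shall concatenate paths supplied by Proposition \ref{prop:step}. Only polynomially many starting points and parameter values will occur, so w.o.p.\ all these paths are available at once, and so are their mirror images in the first coordinate. Durations and excesses add under concatenation. Every piece has overshoot at most $6\sigma/\nu_1$, and hence so does every concatenation.

\subsection{Two kinds of steps}
Let $r_0\le r\le h$. Proposition \ref{prop:step} with $p=0$ and $\theta=6\sigma/r$ gives a \emph{free step}: a path of duration $\lfloor\tau(r)\rfloor$, range at most $r$ and excess at most $4\sigma$. The next lemma gives a step that makes progress in a prescribed direction.

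\begin{lem}\label{lem:directed}
Let $r_0\le r\le h$, and let $u\in\R^{d-1}$ satisfy $|u|=1$. W.o.p.\ there is a path from $0$ to some point $(t,w)$ with $1\le t\le\tau(r/A)$, range at most $6r/A$, excess at most $CA^3\sigma$, overshoot at most $6\sigma/\nu_1$, and
\[
|w|\ge cr/A^3,\qquad u\cdot w\ge|w|/2 .
\]
\end{lem}

\begin{proof}
Put $\theta=A\sigma/r$ and $P=A^3\theta\le1/A$. We first find a tilt near $Pu$ around which $H$ varies little. Start from $p^0=Pu$, and let $p^{j+1}$ maximize $H$ over $\{p':|p'-p^j|\le2\theta\}$. Stop at the first $j$ with $H(p^{j+1})\le(1+1/A)H(p^j)$.

We have $H(p^0)\ge h^{-C}$ by \eqref{Hprop} and Proposition \ref{prop:H}, while $H\le\nu_1$. So the process stops within $CA\log h$ moves, at a point $p$ with
\[
|p-Pu|\le P/A,\qquad H^+(p,\theta)\le(1+1/A)H(p).
\]
Let $t=\lfloor A\sigma/H(p)\rfloor$. Then $A\sigma/2\le tH(p)\le A\sigma$ and $t(H^+(p,\theta)-H(p))\le\sigma$. By \eqref{Hprop},
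\[
H(p)\ge H^*(P/(2d))\ge A^2H^*(12\theta).
\]
Hence $t\le\tau(r/A)$ and $tH^*(2\theta)\le\sigma$.

Proposition \ref{prop:step} now gives a path to some $(t,w)$ with the stated range and overshoot. Its excess $\mathcal X$ satisfies
\begin{equation}\label{excess}
\mathcal X\le p\cdot w-tH(p)+4\sigma\le CA^3\sigma .
\end{equation}
We compare this with two cases of Corollary \ref{cor:lower}.

With tilt $0$ the corollary gives $\mathcal X\ge-2\sigma$. Thus $p\cdot w\ge A\sigma/3$. It follows that $|p||w|\ge A\sigma/(3d)$, and so $|w|\ge cr/A^3$.

Next let $p'$ be any signed permutation of $p$. With tilt $p'$ the corollary gives $\mathcal X\ge p'\cdot w-tH(p)-2\sigma$. We can choose $p'$ with $p'\cdot w\ge|p||w|$. Then \eqref{excess} yields
\[
p\cdot w\ge|p||w|-6\sigma\ge(1-18d/A)|p||w| .
\]
Since $|p-Pu|\le P/A$, we conclude that $u\cdot w\ge|w|/2$.
\end{proof}

\subsection{Returning to the axis}

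\begin{lem}\label{lem:return}
W.o.p., from every point $x$ of the cylinder with $x_1$ polynomial there is a path in the cylinder to the axis, with duration at most $A^4\tau(\max\{|\bar x|,r_0\})$ and excess at most $A^8\sigma$.
\end{lem}

\begin{proof}
If $h-|\bar x|<Ar_0$, first move inward within the cross-section, by a shortest lattice path, to distance $\lceil Ar_0\rceil$ from the walls. This costs at most $A^7\sigma$. For $0<|w|<h$ put
\[
S(w)=\sum_{i=1}^{d-1}\frac{w_i^2}{h^2-w_i^2},\qquad r(w)=\min\{|w|,\,h-|w|\}.
\]
The sum $S(w)$ is within a factor $d$ of its largest term $|w|^2/(h^2-|w|^2)$. So if $S(w')\le S(w)$, then
\begin{equation}\label{monotone}
|w'|\le\sqrt d\,|w|,\qquad h-|w'|\ge(h-|w|)/(2d).
\end{equation}
Direct differentiation gives $|\nabla S(w)|\ge cS(w)/r(w)$. It also shows that the second derivatives of $S$ are at most $CS(w)/r(w)^2$ within distance $r(w)/2$ of $w$.

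As long as the current transversal position $w$ satisfies $|w|>r_0$, take the step of Lemma \ref{lem:directed} with $r=r(w)$ and $u=-\nabla S(w)/|\nabla S(w)|$. The step stays in the cylinder. Its displacement $\Delta w$ satisfies $|\Delta w|\le6r/A$, so Taylor's formula gives
\[
S(w+\Delta w)\le S(w)\bigl(1-c|\Delta w|/r\bigr)\le S(w)(1-cA^{-3}).
\]
By \eqref{monotone}, the distance to the walls never falls below $r_0$. So $r(w)\ge r_0$, and the lemma keeps applying.

During this process $h^{-2}\le S\le dh$. Hence we reach $|w|\le r_0$ within $CA^3\log h$ steps. By \eqref{monotone}, each step has duration at most $\tau(|\bar x|)$. Their total excess is at most $CA^6\sigma\log h$. Finally move to the axis within the cross-section, at a cost of at most $A^7\sigma$.
\end{proof}

\subsection{Arriving at a prescribed time}

\begin{lem}\label{lem:axis}
W.o.p., any two polynomial points of the axis at distance $k\le2A^5\tau(h)$ are joined in the cylinder by a path of excess at most $A^{10d+7}\sigma$.
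\end{lem}

\begin{proof}
Suppose that we are on the axis, at distance $k'>2A^5\tau(r_0)$ from the target. Choose $r\in[r_0,h]$ with $2A^5\tau(r)=k'$. Take a free step at scale $r$, and return to the axis by Lemma \ref{lem:return}. This round has duration between $k'/(4A^5)$ and $k'$, and excess at most $2A^8\sigma$.

After at most $CA^5\log h$ rounds, the remaining distance is at most $2A^5\tau(r_0)$. Cover it along the axis. By \eqref{taubounds} this costs at most $A^{10d+6}\sigma$.
\end{proof}

\subsection{Completing the proof}
Let $\ell=\lceil A^5\tau(h)/2\rceil$. By \eqref{taubounds} and the definition of $\tau$,
\[
\sqrt h/H^*(h^{-1/2+2\eps})\le\ell\le A^6h^d .
\]
Corollary \ref{cor:lower} with $p=0$ and $\theta=6\sigma/h$ shows that w.o.p.
\[
a\bigl((0,v),(k,w)\bigr)\ge k\nu_1-3A^5\sigma\qquad\text{for all }k\le2\ell\text{ and }|v|,|w|\le h .
\]
Together with Lemma \ref{lem:axis}, this gives $|a_k(h)-k\nu_1|\le A^{10d+7}\sigma$ w.o.p.\ for $k\le2\ell$.

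Now let $\ell\le k\le2\ell$. From $(0,v)$ go straight ahead for $\lceil6\sigma/\nu_1\rceil$ edges, and then go to the axis by Lemma \ref{lem:return}. Do the mirror image of this from $(k,w)$. The two durations add up to less than $\ell$, so the two points reached are in the right order. Join them by Lemma \ref{lem:axis}. The straight end pieces absorb the overshoot, so the resulting path stays in the block. Thus w.o.p.
\[
\max_{v,w}|t_k(v,w)-k\nu_1|\le A^{10d+8}\sigma .
\]
All the variables involved have polynomial moments. The two overwhelming bounds therefore imply \eqref{block1} and \eqref{block2}, with $(10d+9)\eps$ in place of $\eps$.\qed

\section{Proofs of the main theorems}\label{sec:proofs}

Fix $\eps\in(0,1/2)$, let $\ell=\ell(h)$ be given by Theorem \ref{thm:block}, and put $\Delta=h^{1/2+\eps}$. Write $T_k=T_k(h)$. Let $s_k$ be its standard deviation, and let $w_k=\|T_k-\E T_k\|_m$ for a fixed $m\ge3$.

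\subsection{Reduction to $T_n$}
For a block of length $\ell$, let $O$ be the difference between the largest and the smallest of its crossing times $t_\ell(v,w)$. By \eqref{block1}, $\|O\|_m\le C\Delta$.

Suppose that a path crosses a block of length at least $\ell$. Its initial part, up to its first visit to the plane at distance $\ell$ from the starting face, is a crossing of the first block of length $\ell$. We may replace this part by an optimal crossing with the same endpoint and any prescribed starting point. The weight increases by at most $O$. Doing this at both ends gives
\begin{equation}\label{ends}
\|a_n(h)-T_n\|_m\le\|t_n(h)-T_n\|_m\le C\Delta\qquad(n\ge2\ell).
\end{equation}
For $k\ge\ell$ we can also divide $[0,k]$ into intervals with lengths in $[\ell,2\ell]$. Bounding the passage times by the sums of the smallest and of the largest crossing times, we get
\begin{equation}\label{crude}
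\|T_k-k\nu_1\|_m+\|t_k(h)-k\nu_1\|_m\le C\Delta k/\ell\qquad(k\ge\ell).
\end{equation}

\subsection{Approximation by an independent sum}

\begin{lem}\label{lem:sum}
Let $M\ge2$, $k\ge M\ell$ and $k'=\lfloor k/M\rfloor$. There are independent copies $X_1,\dots,X_M$ of $T_{k'}$ with
\[
\|T_k-(X_1+\dots+X_M)\|_m\le CM\Delta .
\]
Consequently,
\begin{equation}\label{rec}
|s_k-\sqrt M\,s_{k'}|\le CM\Delta,\qquad w_k\le C\bigl(M^{1/m}w_{k'}+s_k+M\Delta\bigr).
\end{equation}
\end{lem}

\begin{proof}
Let $X_i$ be the face-to-face time of the block over $[(i-1)k',ik']$. It does not depend on the edges within the two end faces, so the $X_i$ are independent. A crossing of $[0,k]$ contains edge-disjoint crossings of these blocks, so $T_k\ge\sum_iX_i$.

Conversely, take an optimal crossing of each block. Modify its beginning as above, so that it starts where the previous crossing ends. Then extend the last crossing by a straight path of fewer than $M$ edges, whose weights are independent of the preceding blocks. The total extra weight has $L^m$ norm at most $CM\Delta$.

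The first bound in \eqref{rec} is now immediate. The second follows from the first and Rosenthal's inequality, which bounds the $L^m$ norm of the centered sum by $C(M^{1/m}w_{k'}+\sqrt M\,s_{k'})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:clt}}
Choose $\eps,\eta>0$ with $\alpha(d+2\eps)+6\eta<1$. Put $M=\lceil n^\eta\rceil$ and $k=\lfloor n/M\rfloor$. For large $n$ we have $k\ge\ell$, and (F3) gives
\begin{equation}\label{dominate}
s_k\ge c\,(k/h^{d-1})^{1/2}\ge M^2\Delta .
\end{equation}
Iterate \eqref{rec}, starting from $k$, until the length lies in $[\ell,M\ell)$. This takes at most $1/\eta$ steps. By \eqref{crude}, the centered $L^m$ norm at the final length is at most $CM\Delta$. By the first bound in \eqref{rec}, all standard deviations met on the way are at most $s_k+CM\Delta$. The factors $M^{1/m}$ multiply to at most $n^{1/m}$. Hence
\[
w_k\le Cn^{1/m}(s_k+M\Delta)\le Cn^{1/m}s_k .
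\]
Take $m\ge12/\eta$. By the Berry--Esseen theorem, the standardized sum of $M$ independent copies of $T_k$ is within Kolmogorov distance
\[
CM^{-1/2}(w_k/s_k)^3\le CM^{-1/4}
\]
of the standard normal law.

By Lemma \ref{lem:sum} and \eqref{ends}, each of $a_n(h)$, $t_n(h)$ and $T_n(h)$ differs from such a sum by at most $CM\Delta$ in $L^2$. By \eqref{dominate}, this is at most $CM^{-3/2}$ times the standard deviation of the sum. The standardized variables therefore differ by $O(M^{-3/2})$ in $L^2$. Chebyshev's inequality completes the proof.\qed

\subsection{Proof of Theorem \ref{thm:wander}}
Let $h=\lfloor n^\alpha\rfloor$, $J=\lceil n^\eta\rceil$ and $h'=3Jh$. Choose $\eta,\eps>0$ with $(\alpha+\eta)(d+2\eps)<1$. For $0\le j<J$, let $X_j$ be the face-to-face time of the block $[0,n]\times[-h,h]^{d-1}$ translated by $3jhe_2$. These variables are independent and identically distributed, and their blocks lie in the cylinder of width $h'$.

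Put $Y=t_n(h')-T_n(h')$. By \eqref{ends} at width $h'$ and (F3) at width $h$, there is $\beta>0$ such that
\[
\E Y\le C(h')^{1/2+\eps}\le n^{-2\beta}s_n,\qquad\text{where }s_n^2=\var X_0 .
\]
If some geodesic stays in the cylinder of width $h$, then
\[
X_0\le a(0,ne_1)\le t_n(h')=T_n(h')+Y\le\min_{j\ge1}X_j+Y .
\]
By Markov's inequality, $\pr(Y>n^{-\beta}s_n)\le n^{-\beta}$. By exchangeability, $\pr(X_0<\min_{j\ge1}X_j)\le1/J$. Finally, $X_0$ is independent of $\min_{j\ge1}X_j$. So Theorem \ref{thm:clt} for $T_n(h)$ gives
\[
\pr\Bigl(0\le X_0-\min_{j\ge1}X_j\le n^{-\beta}s_n\Bigr)\le n^{-\beta}+2n^{-c}.
\]
Adding these three bounds proves the theorem.\qed

\subsection{Proof of Theorem \ref{thm:var}}
The hypothesis gives $H^*(\theta)\le C\theta^2$, and so $\ell\ge ch^{3/2-2\eps}$. For $n\le2\ell$, both upper bounds follow from \eqref{block2}.

Let $n>2\ell$. With $M=2$, \eqref{rec} gives $s_k\le\sqrt2\,s_{\lfloor k/2\rfloor}+C\Delta$ for $k\ge2\ell$. Also $s_k\le C\Delta$ for $\ell\le k<2\ell$. Hence $s_n\le C\Delta\sqrt{n/\ell}$. Together with \eqref{ends} and \eqref{crude}, this yields
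\[
\var a_n(h)\le C\Delta^2n/\ell\le Cnh^{-1/2+4\eps},\qquad
\E a_n(h)-n\nu_1\le C\Delta n/\ell\le Cnh^{-1+3\eps}.
\]
The lower bound $\E a_n(h)\ge\E a(0,ne_1)\ge n\nu_1$ follows from subadditivity. Since $\eps$ is arbitrary, the theorem is proved.\qed

\begin{thebibliography}{99}

\bibitem{Ahl} D.~Ahlberg, \emph{Asymptotics of first-passage percolation on one-dimensional graphs}, Adv. in Appl. Probab. \textbf{47} (2015), 182--209.

\bibitem{Alex} K.~S. Alexander, \emph{Approximation of subadditive functions and convergence rates in limiting-shape results}, Ann. Probab. \textbf{25} (1997), 30--55.

\bibitem{AB} S.~Armstrong and A.~Bou-Rabee, \emph{Fluctuation bounds for rotationally invariant first-passage percolation}, arXiv:2610.42124.

\bibitem{ADH} A.~Auffinger, M.~Damron and J.~Hanson, \emph{50 years of first-passage percolation}, Amer. Math. Soc., 2017; arXiv:1511.03262.

\bibitem{BSS} R.~Basu, V.~Sidoravicius and A.~Sly, \emph{Rotationally invariant first passage percolation: Breaking the $n/\log n$ variance barrier}, arXiv:2604.01214.

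\bibitem{BK} J.~van den Berg and H.~Kesten, \emph{Inequalities for the time constant in first-passage percolation}, Ann. Appl. Probab. \textbf{3} (1993), 56--80.

\bibitem{CD} S.~Chatterjee and P.~S. Dey, \emph{Central limit theorem for first-passage percolation time across thin cylinders}, Probab. Theory Related Fields \textbf{156} (2013), 613--663; arXiv:0911.5702.

\bibitem{DHO} M.~Damron, C.~Houdr\'e and A.~\"Ozdemir, \emph{Fluctuation bounds for first-passage percolation on the square, tube, and torus}, arXiv:2204.06592.

\bibitem{HW} J.~M. Hammersley and D.~J.~A. Welsh, \emph{First-passage percolation, subadditive processes, stochastic networks, and generalized renewal theory}, in: Bernoulli--Bayes--Laplace Anniversary Volume, Springer, 1965, 61--110.

\bibitem{K86} H.~Kesten, \emph{Aspects of first passage percolation}, Lecture Notes in Math. 1180, Springer, 1986, 125--264.

\bibitem{K93} H.~Kesten, \emph{On the speed of convergence in first-passage percolation}, Ann. Appl. Probab. \textbf{3} (1993), 296--338.

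\bibitem{LNP} C.~Licea, C.~M. Newman and M.~S.~T. Piza, \emph{Superdiffusivity in first-passage percolation}, Probab. Theory Related Fields \textbf{106} (1996), 559--591.

\bibitem{Lig} T.~M. Liggett, \emph{Interacting particle systems}, Springer, 1985.

\bibitem{NP} C.~M. Newman and M.~S.~T. Piza, \emph{Divergence of shape fluctuations in two dimensions}, Ann. Probab. \textbf{23} (1995), 977--1005.

\bibitem{OAI} OpenAI, \emph{Strict convexity and differentiability of the planar exponential first-passage limit shape}, preprint, 2026.

\bibitem{Ros} H.~P. Rosenthal, \emph{On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables}, Israel J. Math. \textbf{8} (1970), 273--303.

\bibitem{S1} M.~Spece, \emph{A strict inequality for the time constant of planar random metrics, with an application to proposed variance bounds of order $n^{2/3}$}, arXiv:2612.45403.

\bibitem{S2} M.~Spece, \emph{On the equivalence of uniform curvature and usefulness in planar first-passage percolation}, arXiv:2612.47192.

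\bibitem{Tal} M.~Talagrand, \emph{Concentration of measure and isoperimetric inequalities in product spaces}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{81} (1995), 73--205.

\end{thebibliography}

\end{document}
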